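\documentclass[10pt]{amsproc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem*{thmno}{Theorem}
\newtheorem{ABCthm}{Theorem}
\renewcommand{\theABCthm}{\Alph{ABCthm}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\FF}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\E}[1]{\mathbf{E}_{#1}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\BP}[1]{\mathrm{BP}\langle #1\rangle}
\newcommand{\BPP}{\mathrm{BP}}
\newcommand{\BGL}{\mathrm{BGL}}
\newcommand{\BSU}{\mathrm{BSU}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\bo}{\mathrm{bo}}
\newcommand{\CP}{\mathbf{C}P}
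\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fZ}{\mathfrak{Z}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Conf}{Conf}

\title{Higher chromatic Thom spectra and the Morava stabilizer group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Devalapurkar showed that two conjectures, one in unstable homotopy theory and one about $\E{3}$-centers, would exhibit $\BP{n}$, $k(n)$, $\bo$ and $\tmf$ as Thom spectra over certain $\E{1}$-rings. We show that this conclusion is false at every height $n\geq 2$ and every prime, and that the related conjecture of Hahn and Hopkins fails for $\BP{n}$ whenever $n\geq 2$. The obstruction is the noncommutativity of the Morava stabilizer group. We also disprove the conjecture about centers at every height $n\geq 1$. The existence of the Thom spectra at height $1$ remains open.
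\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}

Let $T(m)$ be Ravenel's summand of the Thom spectrum $X(p^m)_{(p)}$; these spectra interpolate between the sphere and $\BPP$. This article concerns the following conjecture, recorded as \cite[Conjecture 1.1.3]{Dev24}, and its analogues for $\tmf$ and for connective Morava $K$-theory.

\begin{conjecture}[Hahn, Hopkins]\label{hh}
For each $m$, a form of $\BP{m-1}$ is the Thom spectrum of a map $\Omega^2S^{2p^m+1}\to \BGL_1(T(m))$ which detects $v_m$ on the bottom cell.
\end{conjecture}

For $m=0$ this is, after $p$-completion, the theorem of Hopkins and Mahowald that $\HH\FF_p$ is a Thom spectrum over $\Omega^2S^3$ \cite{Mah79,MRS01}. The case $m=1$ follows from the version of that theorem for $\HH\Z_p$.

Over the sphere spectrum, the pattern stops there. Mahowald \cite{Mah87} and Rudyak \cite{Rud98} ruled out connective real and complex $K$-theory as Thom spectra of spherical fibrations. Obstructions for maps with multiplicative structure are due to Angeltveit--Hill--Lawson \cite{AHL09}, to Chatham \cite{Cha19} for $\tmf$, and to Angelini-Knoll--Chaminadour \cite{AKC26} for $\BP{n}$ at $p=2$. These results do not address Conjecture \ref{hh}, and over a base as large as $\mathrm{MU}$ there are positive results (see \cite{Cra26}). The proposal of \cite{Dev24} is that the much smaller rings in Table \ref{table} already suffice.

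\begin{table}[h!]
\centering
\begin{tabular}{c|cccccc}
Height & $0$ & $1$ & $2$ & $n$ & $n$ & $n$\\ \hline
$R$ & $\SSS^\wedge_p$ & $A$ & $B$ & $T(n)$ & $y(n)$ & $y_\Z(n)$\\ \hline
$\Theta(R)$ & $\HH\Z_p$ & $\bo$ & $\tmf$ & $\BP{n}$ & $k(n)$ & $k_\Z(n)$
\end{tabular}
\vspace{0.3cm}
\caption{The base rings of \cite{Dev24} and their proposed Thom spectra. The columns for $A$ and $B$ are taken at $p=2$.}
\label{table}
\end{table}

Here $A$ is the free $\E{1}$-ring with a nullhomotopy of $\nu$, and $y(n)$ is the spectrum of \cite{MRS01}. Of the rings of height at least $2$ we will only need the homology, which is recalled in Section \ref{homology}.

\begin{thmno}[{Devalapurkar, \cite[Theorem A]{Dev24}}]
Assume \cite[Conjectures D and E]{Dev24}. Let $R$ have height $n$, and let $f:\Omega^2S^{2p^{n+1}+1}\to S^{2p^{n+1}-1}$ be a ``charming'' map, such as the Cohen--Moore--Neisendorfer map. Then some map $\fib(f)\to\BGL_1(R)$ has a Thom spectrum with the Steenrod comodule of $\Theta(R)$ as its homology. This Thom spectrum is $p$-adically equivalent to $\Theta(R)$; for $R=B$, this last claim also assumes \cite[Conjecture F]{Dev24}.
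\end{thmno}

One would like to remove the conjectures from this statement. Our main result shows that this is impossible above height $1$, however $f$ and the multiplication on $R$ are chosen.

\begin{ABCthm}\label{main}
Let $p$ be any prime and let $n\geq 2$. Let $R$ be a spectrum of height $n$ in Table \ref{table}, with any $\E{1}$-ring structure, and let $f:\Omega^2S^{2p^{n+1}+1}\to S^{2p^{n+1}-1}$ be any $p$-local map. Then no map $\fib(f)\to \BGL_1(R)$ has a Thom spectrum which is $p$-adically equivalent to $\Theta(R)$.

If $R$ is $T(n)$ or $B$, the Thom spectrum cannot even have the same mod $p$ homology as $\Theta(R)$ as a Steenrod comodule.
\end{ABCthm}

The same argument applies to the conjecture of Hahn and Hopkins.

\begin{ABCthm}\label{hhfalse}
Let $p$ be any prime, let $m\geq 3$, and give $T(m)$ any $\E{1}$-ring structure. No map $\Omega^2S^{2p^m+1}\to\BGL_1(T(m))$ has a Thom spectrum whose mod $p$ homology is isomorphic to that of $\BP{m-1}$ as a Steenrod comodule. In particular, Conjecture \ref{hh} is false for every $m\geq 3$.
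\end{ABCthm}

Here is the idea. Let $M$ be a Thom spectrum of either kind, of height $n$, and let $Y$ be the double loop space of a sphere that appears in its construction. The Thom diagonal makes the $n$th Morava $K$-cohomology of $M$ a finitely generated module over that of $Y$. A subgroup of finite index in the Morava stabilizer group acts trivially on the Morava $K$-theory of $Y$. It therefore acts on that of $M$ by matrices over an essentially commutative ring, so any finite set of its elements generates an algebra of operators of polynomial growth. On the other hand, the translates of the bottom class of $M$ are linearly independent, and for $n\geq 2$ the subgroup contains a free group on two generators.

The Morava $K$-theory of $Y$ was computed by Yamaguchi \cite{Yam88}; see also \cite{Rav93}. The contrast between it and the Morava stabilizer algebra goes back to the work of Mahowald--Ravenel--Shick on the telescope conjecture \cite{MRS01}.

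\subsection{The conjecture about centers}

Of the two hypotheses in Devalapurkar's theorem, Conjecture D is a form of a classical conjecture of Cohen--Moore--Neisendorfer and Gray. Conjecture E concerns the $\E{3}$-center $\fZ_3(R)$. If $R$ is an $\E{2}$-ring, this is its $\E{2}$-Hochschild cohomology; if $R$ is only an $\E{1}$-ring, it is the $\E{2}$-Hochschild cohomology of the Hochschild cohomology of $R$. The conjecture asserts that for $R=X(p^{n+1}-1)_{(p)}$, $A$ or $B$, a certain class $\sigma_n\in\pi_{2p^{n+1}-3}R$ lifts to a class in $\pi_*\fZ_3(R)$ which is killed by $p$. We recall the classes in Section \ref{centers}.

\begin{ABCthm}\label{center}
\cite[Conjecture E]{Dev24} is false at every positive height. More precisely:
\begin{enumerate}
\item For every prime $p$ and every $n\geq 1$, no class in $\pi_*\fZ_3(X(p^{n+1}-1)_{(p)})$ which is killed by $p$ maps to $\sigma_n$.
\item No class in $\pi_5\fZ_3(A)$ maps to $\sigma_1\in\pi_5A$.
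\end{enumerate}
\end{ABCthm}

Thus the conclusion of \cite[Theorem A]{Dev24} is true at height $0$ and false at every height $n\geq 2$. At height $1$ its hypothesis fails in every column of Table \ref{table}; in \cite{Dev24} the cases of $y(1)$ and $y_\Z(1)$ are deduced from that of $T(1)$. We have not been able to decide the conclusion itself at height $1$, nor Conjecture \ref{hh} for $m=2$.

\subsection{Outline}

Section \ref{background} reviews Morava $K$-theory and its multiplicative operations. Section \ref{thom} studies the spectra of Table \ref{table} and the Thom diagonal. Section \ref{unstable} treats $\Omega^2S^{2k+1}$ and the fibers of maps from it to $S^{2k-1}$. Theorems \ref{main} and \ref{hhfalse} are proved in Section \ref{proofs}. Section \ref{centers}, which is independent of the others, proves Theorem \ref{center}. Section \ref{future} lists open questions.

\subsection*{Conventions}

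Homology has coefficients in $\FF_p$, and spaces and spectra are localized at $p$ whenever convenient. The rings $R$ may also be $p$-completed. The Thom spectrum $X^\mu$ of $\mu:X\to\BGL_1(R)$ is the colimit of the associated diagram of left $R$-modules \cite{ABGHR14}.

In Sections \ref{background}--\ref{proofs} we fix $n\geq 2$ and put $q=p^n$. We write $Q$ for the Milnor primitive $Q_n$, of degree $2q-1$. The homology of $\HH_*Z$ with respect to $Q$ is denoted $\HH_*(Z;Q)$, and its dual is $\HH^*(Z;Q)$.

\section{Background on Morava $K$-theory}\label{background}

\subsection{Standard facts}

Make $K_*=\FF_q[u^{\pm1}]$, with $|u|=2$, into a $K(n)_*$-algebra by $v_n=u^{q-1}$. Let $K$ be the homotopy associative ring spectrum representing $K_*\otimes_{K(n)_*}K(n)_*(-)$. Let $S_n$ be the strict Morava stabilizer group. It is an open subgroup of $D^\times$, where $D$ is a central division algebra of dimension $n^2$ over $\mathbf{Q}_p$. We use the following facts; see \cite[Chapter 6]{Rav86} and \cite{Yag80,Wur91}, and for $p=2$ also \cite[Theorem 2.13]{Str99} and \cite{Nas02}.

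\begin{enumerate}
\item[(K1)] $K$ has K\"unneth isomorphisms, and $K^*Z$ is the $K_*$-linear dual of $K_*Z$. The first differential of the Atiyah--Hirzebruch spectral sequence is $v_nQ$, up to a unit.
\item[(K2)] For a space $Y$, the ring $K^*Y$ is graded commutative if $p$ is odd. If $p=2$, then $ab-ba=v_n\,\delta(a)\delta(b)$, where $\delta$ is the Bockstein associated to $v_{n-1}$, so that $\delta^2=0$.
\item[(K3)] The ring $\cK=\pi_*(K\wedge K(n)^{\mathrm{op}})$ is a free module of rank $2^n$ over the image $\Sigma$ of $K_*\BPP$, which is central. The ring $\Sigma$ is $K_*\otimes_{\FF_q}C(S_n,\FF_q)$, where $C$ denotes locally constant functions.
\end{enumerate}

We say that the spectral sequence of a bounded below spectrum $Z$ \emph{collapses} if it has no differentials after $v_nQ$. In that case the skeletal filtration of $K_*Z$ is exhaustive with associated graded $K_*\otimes\HH_*(Z;Q)$, and the filtration of $K^*Z$ is complete with associated graded $K_*\otimes\HH^*(Z;Q)$.

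\begin{lemma}\label{growth}
Let $Y$ be a space and let $c_1,\dots,c_s\in K^*Y$ be homogeneous. The products of $\ell$ of these classes, with repetition allowed, span an $\FF_q$-vector space of dimension at most $(\ell+1)^{2s+1}$.
\end{lemma}

\begin{proof}
For odd $p$ this follows from graded commutativity. For $p=2$, the classes $\delta c_i$ are central by (K2). Reordering a product therefore writes it as a sum of monomials $v_n^j\prod_ic_i^{a_i}\prod_i(\delta c_i)^{b_i}$ with all exponents at most $\ell$.
\end{proof}

\subsection{Multiplicative operations}

Let $\cG$ be the group of homotopy classes of ring automorphisms of $K$ which fix $K_*$. An element $g\in\cG$ is the $K_*$-linear extension of its restriction to $K(n)$.

By (K1), a map $g:K(n)\to K$ is the same as a $K_*$-linear functional $\chi_g:\cK\to K_*$. The K\"unneth isomorphism identifies the two maps $g\circ\mathrm{mult}$ and $\mathrm{mult}\circ(g\wedge g)$ with the bilinear forms $\chi_g(xy)$ and $\chi_g(x)\chi_g(y)$ on $\cK$. (The opposite multiplication in (K3) is there to make this true at $p=2$.) Hence $g\mapsto\chi_g$ is a bijection from $\cG$ to the set of graded $K_*$-algebra maps $\cK\to K_*$. Restricting $\chi_g$ to $\Sigma$ gives the homomorphism $\cG\to S_n$ that records the action on $K^*\CP^\infty$.

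\begin{definition}
Let $\cG_0\subseteq\cG$ be the subgroup which acts as the identity, up to homotopy, on the Postnikov section $\tau_{[0,2q]}K$.
\end{definition}

This Postnikov section has finitely many nonzero homotopy groups, all of them finite. So it has finitely many homotopy classes of self-maps, and $\cG_0$ has finite index in $\cG$.

\begin{lemma}\label{jump}
If $g\in\cG_0$, then $g-1$ raises the skeletal filtration of $K^*Z$ by more than $2q$.
\end{lemma}

\begin{proof}
The self-map $g-1$ of $\tau_{\geq0}K$ lifts to $\tau_{>2q}K$. Since $g$ commutes with $u$, the map $g-1$ carries $\tau_{\geq j}K$ to $\tau_{>j+2q}K$ for every $j$. A class in $K^dZ$ has filtration at least $s$ precisely when it lifts to $(\tau_{\geq s-d}K)^dZ$.
\end{proof}

\begin{lemma}\label{free}
The group $\cG_0$ contains a free group on two generators.
\end{lemma}

\begin{proof}
Choose a homogeneous basis of $\cK$ over $\Sigma$. The structure constants of the multiplication, and the coordinates of the unit, are finitely many locally constant functions on $S_n$ multiplied by powers of $u$. They are constant on some open subgroup $S'$. So for $s\in S'$, the fiber $\cK\otimes_{\Sigma,s}K_*$ is isomorphic as a graded $K_*$-algebra to the fiber at $s=1$. The latter admits an algebra map to $K_*$, namely $\chi_1$. It follows that the image of $\cG\to S_n$ contains $S'$.

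The image of $\cG_0$ thus contains a subgroup of finite index in $S'$. Such a subgroup is Zariski dense in $(D\otimes\overline{\mathbf{Q}}_p)^\times=\mathrm{GL}_n(\overline{\mathbf{Q}}_p)$, and so is not virtually solvable, because $n\geq2$. By Tits' theorem \cite[Theorem 1]{Tit72}, a linear group in characteristic zero which is not virtually solvable contains a free group on two generators. Any lifts of the two generators to $\cG_0$ generate a free group.
\end{proof}

\section{Some Thom spectra}\label{thom}

\subsection{The base rings and their chromatic spectra}\label{homology}

Let $\cA_*$ be the dual Steenrod algebra, with conjugate Milnor generators $\zeta_i$ and $\tau_j$. For odd $p$ put $t_i=\zeta_i$. For $p=2$ put $t_i=\zeta_i^2$ and $\tau_j=\zeta_{j+1}$. At every prime $|t_i|=2p^i-2$ and $|\tau_j|=2p^j-1$, and $\cA_*$ has a basis of monomials in the $t_i$ and $\tau_j$ which are squarefree in the $\tau_j$. We write $E(\cdots)$ for the span of the squarefree monomials in the listed classes. The operation $Q$ is a derivation, with
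\begin{equation}\label{Qaction}
Qt_i=0,\qquad Q\tau_j=0\ \ (j<n),\qquad Q\tau_j=\pm t_{j-n}^{\,q}\ \ (j\geq n),
\end{equation}
where $t_0=1$.

Let $(R,\Theta,r)$ be one of the following triples. The first four occur in Theorem \ref{main}, and the last occurs in Theorem \ref{hhfalse} with $m=n+1$.
\[
\begin{array}{c|c|c|l}
R&\Theta&r&\HH_*R\subseteq\cA_*\\ \hline
T(n)&\BP{n}&n&\FF_p[t_1,\dots,t_n]\\
y(n)&k(n)&n&\FF_p[t_1,\dots,t_n]\otimes E(\tau_0,\dots,\tau_{n-1})\\
y_\Z(n)&k_\Z(n)&n&\FF_p[t_1,\dots,t_n]\otimes E(\tau_1,\dots,\tau_{n-1})\\
B\ (p=n=2)&\tmf&2&\FF_2[t_1^4,t_2^2]\\
T(n+1)&\BP{n}&n+1&\FF_p[t_1,\dots,t_{n+1}]
\end{array}
\]
In every case the homology of $\Theta$ is the subcomodule algebra
\[
\Gamma=\HH_*R\otimes\FF_p[t_{r+1},t_{r+2},\dots]\otimes E(\tau_{n+1},\tau_{n+2},\dots)\subseteq\cA_*.
\]
These calculations are collected in \cite[Sections 3 and 5.2]{Dev24}; for arbitrary forms of $\BP{n}$, see \cite[Section 4]{LN14}. Put
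\[
\overline{R}=\HH_*R/(t_1^q,\dots,t_r^q),\quad P_r=\FF_p[t_i:i>r]/(t_i^q:i>r),\quad \overline{\Gamma}=\Gamma/(\HH_{>0}R)\Gamma .
\]
The algebra $\overline{R}$ is finite-dimensional. By \eqref{Qaction}, $(\Gamma,Q)$ is the Koszul complex of the regular sequence $t_1^q,t_2^q,\dots$. In $\overline\Gamma$ the first $r$ terms of this sequence become zero. Hence
\begin{equation}\label{margolis}
\HH(\Gamma;Q)=\overline{R}\otimes P_r,\qquad \HH(\overline{\Gamma};Q)=E(\tau_{n+1},\dots,\tau_{n+r})\otimes P_r .
\end{equation}

A comodule map to $\cA_*$ is determined by its effect in degree $0$. So any comodule map from $\Gamma$ or $\HH_*R$ to $\cA_*$ is a scalar multiple of the inclusion. We refer to this as \emph{rigidity}.

\begin{definition}
A \emph{model of $\Theta$} is a connective spectrum $M$ with $\HH_*M\cong\Gamma$ as comodules, together with a map $U:M\to k(n)$ which is nonzero on $\HH_0$.
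\end{definition}

\begin{lemma}\label{models}
Let $M$ be a connective spectrum. If $M^\wedge_p\simeq\Theta^\wedge_p$, then $M$ is a model of $\Theta$. If $\Theta$ is $\BP{n}$ or $\tmf$, it suffices that $\HH_*M\cong\Gamma$ as comodules.
\end{lemma}

\begin{proof}
Suppose that $\Theta$ is $\BP{n}$ or $\tmf$. Then $\HH(\Gamma;Q)$ is concentrated in even degrees by \eqref{margolis}, so the generator of $\HH^0(M;Q)$ survives to a map $M\to K(n)$. This lifts to $k(n)$ because $M$ is connective. In the other cases, use the quotient map $\Theta\to k(n)$ and the fact that $k(n)$ is $p$-complete.
\end{proof}

\begin{prop}\label{independent}
Let $M$ be a model of $\Theta$. Then the Atiyah--Hirzebruch spectral sequence of $M$ collapses, and the classes $gU\in K^0M$, for $g\in\cG_0$, are linearly independent over $\FF_q$.
\end{prop}

\begin{proof}
We have $\cK=\pi_*(K\wedge k(n)^{\mathrm{op}})$, and the spectral sequence computing this ring is multiplicative. By \eqref{margolis},
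\[
\HH_*(k(n);Q)=\FF_p[t_i:i\geq1]/(t_i^q:i\geq 1)\otimes E(\tau_0,\dots,\tau_{n-1}).
\]
The $t_i$ come from $\BPP$, and $\tau_0,\dots,\tau_{n-1}$ have degree too small to support a differential. So the spectral sequence of $k(n)$ collapses.

By rigidity, $U_*:\HH_*M\to\HH_*k(n)$ is the inclusion of $\Gamma$, up to a unit. By \eqref{margolis} it is injective on $Q$-homology, and its image there contains $P_n$. The injectivity shows that the spectral sequence of $M$ collapses too.

Let $I\subseteq\cK$ be the two-sided ideal generated by the elements of filtration at most $2q$ which are killed by $\chi_1$. Each of $t_1,\dots,t_n,\tau_0,\dots,\tau_{n-1}$ has a lift to $I$: take any lift and subtract its image under $\chi_1$. The ideal generated by these classes, together with $P_n$, spans $\HH_*(k(n);Q)$. Induction on the filtration now gives
\begin{equation}\label{span}
\cK=U_*(K_*M)+I .
\end{equation}

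For $g\in\cG_0$, Lemma \ref{jump} shows that $\chi_g$ and $\chi_1$ agree in filtration at most $2q$. Hence $\chi_g(I)=0$. The class $gU$ is the functional $\chi_g\circ U_*$ on $K_*M$. By \eqref{span}, a linear relation among the $gU$ is therefore a linear relation among the $\chi_g$. After setting $u=1$, these are distinct algebra maps to the field $\FF_q$, so they are independent by Dedekind's lemma.
\end{proof}

\subsection{The Thom diagonal}

Give $R$ any $\E{1}$-ring structure, let $X$ be simply connected, and let $M=X^\mu$ for a map $\mu:X\to\BGL_1(R)$. The Thom diagonal $\Delta:M\to X_+\wedge M$ is a counital, coassociative map of $R$-modules. It makes $\HH^*(M;Q)$ a module over $\HH^*(X;Q)$.

\begin{prop}\label{fg}
Suppose that $\HH_*M\cong\Gamma$ as comodules. Then $\HH_*X\cong\overline\Gamma$ compatibly with $Q$, and $\HH^*(M;Q)$ is finitely generated over $\HH^*(X;Q)$.
\end{prop}

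\begin{proof}
Postnikov truncation gives an $\E{1}$-map $R\to\HH\FF_p$. By rigidity, it identifies the ring $\HH_*R$ with the subalgebra of $\cA_*$ listed above. Since $X$ is simply connected, there is a Thom class $\kappa:M\to\HH\FF_p$. This is a map of $R$-modules, and $(1\wedge\kappa)\Delta$ induces the Thom isomorphism $\HH\FF_p\wedge_RM\simeq\HH\FF_p\wedge X_+$.

The map $\kappa_*:\HH_*M\to\cA_*$ is $\HH_*R$-linear, and by rigidity it is an isomorphism onto $\Gamma$. So $\HH_*M$ is the free $\HH_*R$-module $\Gamma$. The K\"unneth spectral sequence for
\[
\HH\FF_p\wedge_RM\simeq\HH\FF_p\wedge_{\HH\FF_p\wedge R}(\HH\FF_p\wedge M)
\]
then shows that the map
\[
\epsilon:\HH_*M\xrightarrow{\Delta_*}\HH_*X\otimes\HH_*M\xrightarrow{1\otimes\langle\kappa,-\rangle}\HH_*X
\]
induces an isomorphism $\overline\Gamma\cong\HH_*X$. Since $1\notin Q\Gamma$, the map $\epsilon$ commutes with $Q$. By coassociativity it is a map of $\HH_*X$-comodules.

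Now pass to $Q$-homology. The coaction of $\HH_*(X;Q)$ on $\HH_*(M;Q)=\overline R\otimes P_r$ is $\overline R$-linear, because $\Delta$ is $R$-linear. So the subspaces $\overline{R}_{\geq i}\otimes P_r$ form a finite filtration by subcomodules. Its quotients are finite sums of shifts of the comodule $P_r=\HH_*(M;Q)/\overline{R}_{>0}\HH_*(M;Q)$. By \eqref{margolis}, $\epsilon$ embeds this comodule in $\HH_*(X;Q)$, so its dual is a cyclic $\HH^*(X;Q)$-module. Dualizing the filtration proves the claim.
\end{proof}

\section{Some unstable homotopy theory}\label{unstable}

\subsection{Double loop spaces of spheres}

Let $Y=\Omega^2S^{2k+1}$ with $k\geq2$. We recall its homology from \cite[Chapter III]{CLM76}; see also \cite{Yam88,Rav93}. There is a basis of monomials, squarefree in the $x_j$, in primitive classes
\[
x_j\quad(j\geq0,\ |x_j|=2kp^j-1),\qquad y_j\quad(j\geq1,\ |y_j|=2kp^j-2).
\]
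At $p=2$ one has $y_j=x_{j-1}^2$. The Nishida relations give
\[
Qy_j=0,\qquad Qx_j=0\ \ (j\leq n),\qquad Qx_j=\pm y_{j-n}^{\,q}\ \ (j>n).
\]
Give $x_j$ and $y_j$ weight $p^j$. Snaith's theorem \cite{Sna74} splits $\Sigma^\infty Y_+$ as $\bigvee_{w\geq0}D_w$, where $D_w$ is finite and $\HH_*D_w$ is spanned by the monomials of weight $w$. Their degrees lie between $(2k-1)w$ and $2kw$, and the upper bound is strict if $w>0$.

It follows that $\HH_*(Y;Q)$ is the coalgebra $E(x_0,\dots,x_n)\otimes\bigotimes_{j\geq1}\FF_p[y_j]/(y_j^q)$. Its dual is the algebra
\begin{equation}\label{C}
\HH^*(Y;Q)=\Lambda(b_0,\dots,b_n)\otimes\bigotimes_{j\geq1,\ 0\leq i<n}\FF_p[a_{j,i}]/(a_{j,i}^p),
\end{equation}
where $b_j$ is dual to $x_j$ and $a_{j,i}$ is dual to $y_j^{p^i}$.

\begin{prop}\label{trivial}
The Atiyah--Hirzebruch spectral sequence of $Y$ collapses, and $\cG_0$ acts trivially on $K^*Y$.
\end{prop}

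\begin{proof}
The class $b_j$ has weight $w=p^j$ and degree $2kw-1$. The class $a_{j,i}$ has weight $w=p^{i+j}$ and degree $2kw-2p^i$. So each algebra generator in \eqref{C} lies in some $\HH^*(D_w;Q)$ in degree at least $2kw-2p^{n-1}$, while $D_w$ has no cohomology above degree $2kw$.

The remaining differentials have length greater than $2q-1$, so they vanish on the generators. By multiplicativity, the spectral sequence collapses.

Lift each generator to a class $c$ in the corresponding summand $K^*D_w$. For $g\in\cG_0$, the class $gc-c$ lies in the same summand, and by Lemma \ref{jump} it has filtration greater than $2kw$. Hence $gc=c$. These lifts generate a dense $K_*$-subalgebra of $K^*Y$, and $g$ is a continuous $K_*$-algebra map. So $g$ is the identity on $K^*Y$.
\end{proof}

\subsection{Fibers of maps to a sphere}

Now take $k=p^{n+1}$. Let $X$ be the fiber of an arbitrary map $f:Y\to S^{2k-1}$; it is simply connected.

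\begin{prop}\label{fiber}
Suppose that $\HH_*X\cong\overline\Gamma$ compatibly with $Q$, for one of the triples with $r=n$. Then $\HH^*(X;Q)$ is generated by $q$ elements as a module over $\HH^*(Y;Q)$.
\end{prop}

\begin{proof}
Put $e=2k-2$. The Wang sequence
\[
\cdots\to\HH^jY\to\HH^jX\xrightarrow{\omega}\HH^{j-e}X\to\HH^{j+1}Y\to\cdots
\]
is, up to signs, a sequence of $\HH^*Y$-modules compatible with $Q$. Write $[V]$ for the Poincar\'e series of $V$ in a variable $s$. Exactness gives
\[
[\HH^*Y]=[\ker\omega]+s^{e+1}[\coker\omega],\qquad(1-s^e)[\HH^*X]=[\ker\omega]-s^e[\coker\omega].
\]
The two left sides are equal. Indeed, $\tau_{n+1+j}$ and $t_{n+1+j}$ have the degrees of $x_j$ and $y_j$, except that $t_{n+1}$, of degree $e$, has no partner. Hence $\omega$ is onto.

Writing $C=\HH^*(Y;Q)$ and $N=\HH^*(X;Q)$, we obtain a long exact sequence of $C$-modules
\[
\cdots\to C^j\to N^j\xrightarrow{\omega}N^{j-e}\xrightarrow{\partial}C^{j+2q-1}\to\cdots .
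\]
We need two facts about degrees. Both use $k>q$.
\begin{enumerate}
\item[(i)] $N^{qe}=0$. Give $t_{n+1+j}$ and $\tau_{n+1+j}$ weight $p^j$. A monomial of weight $w$ has degree between $ew$ and $2kw$, and only $t_{n+1}^w$ attains the lower bound. Since $qe>2k(q-1)$, the only monomial of degree $qe$ is $t_{n+1}^q$. This vanishes in \eqref{margolis}.
\item[(ii)] $C^{je+2q-1}$ is zero for $0<j<q$, and is spanned by $b_n$ for $j=q$. The degree in question is $2kj+2(q-j)-1$. It is less than $(2k-1)(j+1)$, so only weights $w\leq j$ can occur. For $j<q$ it exceeds $2kj$, so no weight occurs. For $j=q$ it equals $2kq-1$, and the only monomial of this degree and of weight at most $q$ is $x_n$.
\end{enumerate}

By (ii), $\omega:N^{je}\to N^{(j-1)e}$ is onto for $0<j<q$. Choose $\gamma\in N^{(q-1)e}$ with $\omega^{q-1}\gamma=1$. By (i), $\gamma$ is not in the image of $\omega$. So $\partial\gamma$ is a nonzero multiple of $b_n$.

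In particular $b_n$ maps to zero in $N$, and so it annihilates $N$ and the image of $\partial$. The annihilator of $b_n$ in \eqref{C} is $b_nC$. Hence the kernel of $C\to N$, which is the image of $\partial$, equals $b_nC$.

The elements $\gamma,\omega\gamma,\dots,\omega^{q-1}\gamma=1$ are therefore linearly independent over $C/b_nC$: apply powers of $\omega$ to a relation, and use $\omega(1)=0$. The submodule that they generate has Poincar\'e series $(1+s^e+\dots+s^{(q-1)e})[C/b_nC]$. By \eqref{margolis} and \eqref{C} this equals $[N]$, so they generate $N$.
\end{proof}

\section{Chromatic Thom spectra}\label{proofs}

\subsection{Statement of the obstruction}

The obstruction involves only the coaction, and makes no reference to a base ring.

\begin{theorem}\label{obstruction}
Let $M$ be a model of $\BP{n}$, $k(n)$, $k_\Z(n)$ or $\tmf$, where $n\geq2$. Let $Y=\Omega^2S^{2k+1}$ with $k\geq 2$, and let $M\to Y_+\wedge M$ be a coaction which is counital and coassociative up to homotopy. Then $\HH^*(M;Q)$ is not finitely generated over $\HH^*(Y;Q)$.
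\end{theorem}

\subsection{The proofs of Theorems \ref{obstruction}, \ref{main} and \ref{hhfalse}}

Suppose that $\HH^*(M;Q)$ is finitely generated over $\HH^*(Y;Q)$.

\subsubsection*{Step 1}
The coaction makes $K^*M$ a filtered module over $K^*Y$. The spectral sequences of $M$ and $Y$ collapse, by Propositions \ref{independent} and \ref{trivial}, so the associated graded module is finitely generated. Both filtrations are complete. By successive approximation, lifts of the generators generate $K^*M$ over $K^*Y$. Choose homogeneous generators $z_1,\dots,z_d$, and enlarge the list so that $z_1=U$.

\subsubsection*{Step 2}
Every $g\in\cG$ is multiplicative, so $g(cz)=g(c)g(z)$ for $c\in K^*Y$ and $z\in K^*M$. By Proposition \ref{trivial}, $\cG_0$ acts on $K^*M$ by $K^*Y$-linear maps. Use Lemma \ref{free} to choose $g,h\in\cG_0$ which generate a free group, and write
\[
gz_i=\sum_jc_{ij}z_j,\qquad hz_i=\sum_jc'_{ij}z_j
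\]
with $c_{ij},c'_{ij}\in K^*Y$ homogeneous.

Let $w$ be a word of length $\ell$ in the letters $g$ and $h$. By linearity, $wU$ is a sum of terms $cz_j$, where $c$ is a product of $\ell$ of these $2d^2$ coefficients. By Lemma \ref{growth}, all such classes $wU$ lie in one $\FF_q$-vector space of dimension at most $d(\ell+1)^{4d^2+1}$.

\subsubsection*{Step 3}
The $2^\ell$ words of length $\ell$ are distinct elements of $\cG_0$. By Proposition \ref{independent}, the classes $wU$ are linearly independent. Thus $2^\ell\leq d(\ell+1)^{4d^2+1}$ for every $\ell$, which is false. This proves Theorem \ref{obstruction}.\qed

\begin{proof}[Proof of Theorem \ref{hhfalse}]
Put $n=m-1\geq 2$ and $Y=\Omega^2S^{2p^m+1}$. A Thom spectrum $M=Y^\mu$ with the homology of $\BP{n}$ is a model of $\BP{n}$, by Lemma \ref{models}. Proposition \ref{fg}, for the triple $(T(n+1),\BP{n},n+1)$, shows that $\HH^*(M;Q)$ is finitely generated over $\HH^*(Y;Q)$. This contradicts Theorem \ref{obstruction}.
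\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $Y=\Omega^2S^{2p^{n+1}+1}$ and $X=\fib(f)$. If $M=X^\mu$ violates either assertion of the theorem, then $M$ is a model of $\Theta(R)$, by Lemma \ref{models}. By Proposition \ref{fg}, $\HH^*(M;Q)$ is finitely generated over $\HH^*(X;Q)$, and $\HH_*X\cong\overline\Gamma$. By Proposition \ref{fiber}, $\HH^*(X;Q)$ is finitely generated over $\HH^*(Y;Q)$. The coaction $M\to X_+\wedge M\to Y_+\wedge M$ therefore contradicts Theorem \ref{obstruction}.
\end{proof}

\subsection{Remark on the proof}

\begin{remark}
The hypothesis $n\geq2$ enters through Lemma \ref{free}. At height $1$ the stabilizer group is abelian, and the argument gives no contradiction. The size of the base ring enters through the finite-dimensionality of $\overline R$. The proof of Proposition \ref{fg} has no analogue over $\mathrm{MU}$, so the argument does not obstruct Thom spectra over that ring.
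\end{remark}

\section{Centers of Thom spectra}\label{centers}

\subsection{Ravenel's spectra}

Fix $n\geq1$, put $m=p^{n+1}-1$, and let $R=X(m)_{(p)}$. This is the Thom spectrum of a double loop map out of $\Omega^2\BSU(m)$. There is a unital map $\Sigma^{-2}\CP^m\to R$, and $\HH_*(R;\Z_{(p)})$ is polynomial on the images of the positive-dimensional cells. By \cite[Remark 3.1.11]{Dev24}, the class $\sigma_n$ is the composite
\[
S^{2m-1}\to\Sigma^{-2}\CP^m\to R,
\]
where the first map attaches the top cell of $\Sigma^{-2}\CP^{m+1}$.

Let $\cU=\int_{S^1\times\mathbf{R}}R$ be the enveloping algebra, so that $\fZ_3(R)=\Hom_\cU(R,R)$; see \cite{Fra13} and \cite[Section 5.3]{HA}. For a spectrum $N$, put
\[
W(N)=\Hom_\cU(R,N\wedge R).
\]
This functor is exact, it sends $\SSS$ to $\fZ_3(R)$, and it has a natural map to $N\wedge R$. If $N$ is an $\E{\infty}$-ring, then $W(N)$ is the center of $N\wedge R$ in $N$-modules. In that case it is an $\E{3}$-$N$-algebra, automorphisms of $N$ act on it by $\E{3}$-maps, and $W(N)\to N\wedge R$ is a ring map.

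Let $\KU$ be $p$-complete complex $K$-theory, with Bott class $u$, and put $W=W(\KU)$. Let $\psi$ be the Adams operation $\psi^a$ with $a=1+p^{n+1}$. It is an $\E{\infty}$-automorphism of $\KU$.

\begin{lemma}\label{even}
The homotopy of $W$ is concentrated in even degrees.
\end{lemma}

\begin{proof}
We use a calculation as in \cite{Fra13,Kla18}. Write $V=\BSU(m)$, and let $LV$ be its free loop space. The Thom isomorphism identifies $\HH\Z\wedge R$ with $\HH\Z_{(p)}\wedge\Omega^2V_+$ as an $\E{2}$-algebra. Nonabelian Poincar\'e duality \cite[Section 5.5.6]{HA} then identifies $\HH\Z\wedge\cU$ with $\HH\Z_{(p)}\wedge\Omega LV_+$. Its action on $\HH\Z\wedge R$ comes from the fiber sequence $\Omega^2V\to V\to LV$. Hence $\cU$ is connective, $\pi_0\cU=\Z_{(p)}$, and
\[
\HH\Z_{(p)}\wedge_\cU R\simeq\HH\Z_{(p)}\wedge V_+ .
\]
The homotopy of the right side is free and even. So the $\cU$-module $R$ has a cell structure with only even cells.

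Since $\pi_*(\KU\wedge R)$ is even, the skeleta of $R$ exhibit $W$ as the limit of a tower of spectra with even homotopy, whose maps are surjective on homotopy. The limit has even homotopy.
\end{proof}

The next lemma extracts from the $\E{3}$-structure the reduction mod $p$ of McClure's operation \cite[Chapter IX]{BMMS86}.

\begin{lemma}\label{theta}
There is a function $\theta:\pi_0W\to\pi_0W/p$ which commutes with $\psi$ and satisfies $\theta(x+pw)=\theta(x)+w^p$.
\end{lemma}

\begin{proof}
Let $C_p=\Conf_p(\mathbf{R}^3)/\Sigma_p$. By \cite[Chapter III]{CLM76}, its reduced suspension spectrum is $p$-locally the Moore spectrum $S^{2p-3}\cup_pe^{2p-2}$, which is the bottom of $B\Sigma_p$. So $\widetilde{\KU}{}^0(C_p)=\Z/p$ is generated by $\varepsilon=p-\rho$, where $\rho$ is the permutation representation. We have $\varepsilon^2=0$ and $\psi\varepsilon=a^{p-1}\varepsilon=\varepsilon$.

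By Lemma \ref{even}, $W^0(C_p)=\pi_0W\oplus(\pi_0W/p)\varepsilon$. Define $\theta$ by writing the total power operation $\cP:\pi_0W\to W^0(C_p)$ as
\[
\cP(x)=x^p+\theta(x)\varepsilon .
\]
Since $\psi$ is an $\E{3}$-map and fixes $\varepsilon$, it commutes with $\theta$.

The class $\cP(p)$ comes from the representation $(\mathbf{C}^p)^{\otimes p}$ of $\Sigma_p$. On a subgroup of order $p$, this is $p$ trivial representations plus $p^{p-1}-1$ regular ones. Hence $\cP(p)=p^p+(1-p^{p-1})\varepsilon=p^p+\varepsilon$. It follows that
\[
\cP(pw)=\cP(p)\cP(w)=p^pw^p+w^p\varepsilon .
\]

Finally, $\cP(x+y)-\cP(x)-\cP(y)$ is a sum of transfers $T_i(x,y)$ from the covers $\Conf_p(\mathbf{R}^3)/(\Sigma_i\times\Sigma_{p-i})$, for $0<i<p$. Since $i!\,(p-i)!$ is a unit, $T_i(x,y)$ is a unit multiple of the transfer from $\Conf_p(\mathbf{R}^3)$ of the product of $i$ copies of $x$ and $p-i$ copies of $y$. This product is multilinear. So $T_i(x,pw)$ is divisible by $p$, and its $\varepsilon$-component vanishes.
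\end{proof}

Let $J$ be the fiber of $\psi-1:\KU\to\KU$, with its unit map $\SSS\to J$. Since $\KU_*R$ is even, $\pi_{2m-1}(J\wedge R)$ is the cokernel of $\psi-1$ on $\KU_{2m}R$.

\begin{lemma}\label{einv}
The operation $\psi$ acts trivially on $\KU_*(R)/p$. Under the resulting map $\pi_{2m-1}(J\wedge R)\to\KU_{2m}(R)/p$, the class $\sigma_n$ goes to a nonzero multiple of $u^m$.
\end{lemma}

\begin{proof}
The group $\KU_0\CP^\infty$ has a basis given by the numerical polynomials $\binom{z}{j}$. The operation $\psi$ acts by $z\mapsto a'z$, where $a'=a^{\pm1}=1+cp^{n+1}$ for a $p$-adic unit $c$. From the congruence
\[
(1+T)^{a'z}\equiv(1+T)^z(1+T^{p^{n+1}})^{cz}\pmod p
\]
we get
\[
\binom{a'z}{j}\equiv\binom{z}{j}\quad(j\leq m),\qquad\binom{a'z}{m+1}\equiv\binom{z}{m+1}+cz\pmod p .
\]
Also $\psi u\equiv u$ mod $p$. The image of $\KU_*(\Sigma^{-2}\CP^m)$ generates the algebra $\KU_*R$, so the first congruence proves the first claim.

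Up to sign, the image of $\sigma_n$ in the cokernel of $\psi-1$ is obtained by applying $\psi-1$ to a class in $\KU_{2m}(\Sigma^{-2}\CP^{m+1})$ which generates the top cell. The class $z$ generates the bottom cell, which maps to the unit of $R$. So the second congruence proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{center}(1)]
Suppose that $s\in\pi_{2m-1}\fZ_3(R)$ lifts $\sigma_n$ and that $ps=0$. By Lemma \ref{even}, $\pi_{2m-1}W(J)$ is the cokernel of $\psi-1$ on $\pi_{2m}W$. Represent the image of $s$ in this group by $u^mw_0$, with $w_0\in\pi_0W$. By Lemma \ref{einv}, $w_0$ maps to a nonzero constant in $\KU_0(R)/p$.

Since $ps=0$, there is an $x\in\pi_0W$ with $(\psi-1)(u^mx)=pu^mw_0$; that is, $a^m\psi(x)=x+pw_0$. Because $n\geq1$, we have $a\equiv1$ mod $p^2$. Hence $\psi(x)=x+pw$ for some $w\equiv w_0$ mod $p$. Lemma \ref{theta} gives
\[
\psi\theta(x)-\theta(x)=w_0^p\quad\text{in }\pi_0W/p .
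\]
Map this equation to $\KU_0(R)/p$. The left side becomes zero, by Lemma \ref{einv}, while the right side becomes a nonzero constant. This is a contradiction.
\end{proof}

\subsection{The ring $A$}

The $4$-skeleton of $A$ is the cone on $\nu$, and $\sigma_1\in\pi_5A$ is a class on this skeleton which projects to $\eta$ on the top cell \cite[Section 3.2]{Dev24}.

\begin{proof}[Proof of Theorem \ref{center}(2)]
For an $\E{\infty}$-ring $N$, let $Z(N)$ be the Hochschild cohomology of $N\wedge A$ over $N$. This is an $\E{2}$-ring, naturally in $N$, so its homotopy has a Browder bracket of degree $1$. The $\E{1}$-ring $A$ is obtained from $\SSS$ by attaching one $4$-cell. This gives a natural fiber sequence
\[
\Sigma^{-5}N\wedge A\to Z(N)\to N\wedge A .
\]
Let $\partial\in\pi_{-5}Z(\SSS)$ be the image of the unit.

By definition, $\fZ_3(A)$ is the center of $Z(\SSS)$, and it acts through an $\E{2}$-map $\fZ_3(A)\wedge Z(\SSS)\to Z(\SSS)$. Brackets between the two smash factors vanish. So if $\sigma_1$ lifts to $\fZ_3(A)$, it has a lift $z\in\pi_5Z(\SSS)$ with $[\partial,z]=0$.

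Take $N=\tau_{\leq1}\SSS$. Since $\nu$ is null in $N$, the algebra $N\wedge A$ is free on a class $t$ of degree $4$. Its homotopy $(\pi_*N)[t]$ lies in degrees congruent to $0$ and $1$ mod $4$, and $\sigma_1$ maps to $\eta t$. The class $t$ lifts to some $\tilde t\in\pi_4Z(N)$, because the obstruction is the commutator of $t$ with itself. The map $\pi_5Z(N)\to\pi_5(N\wedge A)$ is injective, because $\pi_{10}(N\wedge A)=0$. So $z$ maps to $\eta\tilde t$.

The image of $[\partial,\tilde t\,]$ in $\pi_0(N\wedge A)=\Z$ can be computed after mapping to $Z(\HH\Z)$, the Hochschild cohomology of $\Z[t]$. There $\partial$ is the derivation $\pm d/dt$, and the Gerstenhaber bracket $[\partial,t]$ is $\pm1$. Therefore $[\partial,z]$ maps to $\eta\neq0$ in $\pi_1(N\wedge A)$, contradicting $[\partial,z]=0$.
\end{proof}

\section{Future directions}\label{future}

The following questions are not settled here.

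\begin{enumerate}
\item Is the conclusion of \cite[Theorem A]{Dev24} true at height $1$, and is Conjecture \ref{hh} true for $m=2$? By Theorem \ref{center}, a construction at height $1$ cannot come from Conjecture E.
\item For $n\geq2$, is $\Theta(R)$ a Thom spectrum over $R$ on some other space $X$? Proposition \ref{fg} determines $\HH_*X$ with its action of $Q_n$, but our argument also needs control of the stabilizer action on $K^*X$.
\item Does the $2$-local orientation $\mathrm{MString}\to\tmf$ split? Theorem \ref{main} rules out the Thom spectrum through which \cite{Dev24} approaches this question, but it does not bear on the splitting itself.
\end{enumerate}

\end{document}
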